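# Hölder continuity and its failure for kinetic equations of p-Laplace type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weak solutions of the kinetic $p$-Laplace equation $\partial_tu+v\cdot\nabla_xu=\operatorname{div}_v(|\nabla_vu|^{p-2}\nabla_vu)$ are locally Hölder continuous for every $1<p<\infty$ and every dimension $d$. We also determine when the same holds for all equations with measurable coefficients and $p$-growth: exactly when $p=2$, or $d=1$ and $p>2$. In every other case we construct a bounded discontinuous solution.

## 1. Introduction

Write $z=(t,x,v)\in\mathbb R\times\mathbb R^d\times\mathbb R^d$ and $Y=\partial_t+v\cdot\nabla_x$. On functions of $z$, the operators $\nabla$ and $\operatorname{div}$ act in $v$. For $1<p<\infty$ consider

$$Yu=\operatorname{div}A(z,u,\nabla u),\qquad A(z,u,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\quad |A(z,u,\xi)|\le\Lambda|\xi|^{p-1},\tag{1}$$

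where $A$ is a Carathéodory function. A *solution* is a bounded function $u$ with $\nabla u\in L^p_{\rm loc}$ that satisfies (1) in distributions.

Let $\mathcal M$ be the set of symmetric matrices with eigenvalues in $[\Lambda^{-2/p},\Lambda^{2/p}]$. A special case of (1) is

$$Yu=\operatorname{div}A_{a(z)}(\nabla u),\qquad A_a(\xi)=(a\xi\cdot\xi)^{\frac{p-2}2}a\xi,\tag{2}$$

with $a(z)\in\mathcal M$ measurable. Each $A_a$ is odd and monotone. The choice $a=I$ gives the kinetic $p$-Laplace equation.

### Previous results

Without the variable $x$, solutions of (1) are Hölder continuous for all $p$, by work of DiBenedetto and Chen–DiBenedetto; see [D].

In the kinetic case with $p=2$, local boundedness is due to Pascucci–Polidoro [PP], and Hölder continuity to Wang–Zhang [WZ] and Golse–Imbert–Mouhot–Vasseur [GIMV]. Garain–Nyström [GN] treated nonlinear $A$ with $p=2$, and Nyström [N] treated $A_2$-weighted ellipticity.

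Hölder continuity for $p\ne2$ was posed in [GN, §6, Problem 2]. The best previous result is due to Dietert, Niebel and Zacher [DNZ]. They prove local boundedness for $2-\frac2{3d+2}<p<2+\frac2d$ and leave the Hölder estimate for (1) as an open problem. To my knowledge, continuity was not known for any $p\neq2$, even for $a=I$.

### New results

**Theorem A.** Let $d\ge1$ and $1<p<\infty$. Suppose that $|a(t,x,v)-a(t,x,v')|\le\varpi(|v-v'|)$ for a modulus of continuity $\varpi$. Then every solution of (2) is locally Hölder continuous, with an exponent depending only on $d,p,\Lambda$.

No regularity of $a$ in $(t,x)$ is assumed.

**Theorem B.** Let $d=1$ and $p>2$. Then every solution of (1) is locally Hölder continuous, with an exponent depending only on $p,\Lambda$.

In both theorems, the Hölder norm on a compact set is bounded in terms of $d,p,\Lambda,\|u\|_\infty$, the set, the domain and, in Theorem A, $\varpi$.

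**Theorem C.** Suppose that (i) $p>2$ and $d\ge2$, or (ii) $1<p<2$ and $d\ge1$. Then for some $\Lambda$ there is an equation (2) with a solution $0\le u\le1$ whose essential oscillation equals $1$ in every neighbourhood of some interior point.

For $p=2$, a solution of (1) solves a linear equation with a symmetric, measurable, uniformly elliptic matrix (use formula (13) below). It is therefore Hölder continuous by [GIMV]. This gives the complete answer.

**Corollary.** All solutions of all equations (1) are continuous if and only if $p=2$, or $d=1$ and $p>2$. In these cases they are locally Hölder continuous.

Our exponents come from compactness and are not explicit. We do not prove Harnack inequalities.

### Method

We adapt the two-phase compactness argument of [N, §6], which builds on [GIMV]. There, a sequence of counterexamples converges to a two-valued function. The diffusive energy makes this limit independent of $v$. Testing with velocity profiles then gives monotonicity along their mean velocities, which forbids a jump.

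For $p\ne2$ the equation is not homogeneous in $u$, and our two phases are the sets where a blow-up limit is finite and infinite. (Infinity sets of parabolic supersolutions are studied in [KLP].) For Theorem A we spread the infinite phase with barriers. For Theorem B we create a two-phase limit on the hyperplane $v=0$, and test with profiles whose mean velocity tends to infinity. For Theorem C we choose the coefficients to bias the mean velocity of sublevel sets, so that a jump survives.

## 2. Tools

From now on $p\ne2$, and $p'=p/(p-1)$. Infima, oscillations and inequalities between measurable functions are understood almost everywhere. Constants never depend on the index of a sequence of solutions.

Put $z_0\circ z=(t_0+t,\,x_0+x+tv_0,\,v_0+v)$. The classes (1) and (2) are preserved by $u\mapsto \text{const}\pm u$ and by

$$u\mapsto k^{-1}u\big(z_0\circ(Tt,TRx,Rv)\big),\qquad k^{p-2}=R^p/T.\tag{3}$$

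Accordingly, we say that the cylinder $Q=Q_{T,R}(z_0)=z_0\circ\big((-T,0)\times B_{TR}\times B_R\big)$ has *level* $k=(R^p/T)^{1/(p-2)}$. We also write

$$\tfrac12Q=z_0\circ\big((-T/2,0)\times B_{TR/2}\times B_{R/2}\big),\qquad \mathcal B_r=(-r,0)\times B_r\times B_r.$$

**Lemma 1** (compare [N, Lemma 2.2]). Let $u,f\in L^1_{\rm loc}$, $\nabla u\in L^p_{\rm loc}$, $F\in L^{p'}_{\rm loc}$ and $Yu\le\operatorname{div}F+f$. If $\beta'\ge0$ is bounded, Lipschitz and piecewise $C^1$ on an interval containing the range of $u$, then
$$Y\beta(u)+\beta''(u)F\cdot\nabla u\le\operatorname{div}(\beta'(u)F)+\beta'(u)f.$$
If $F\cdot\nabla u\ge0$, then also $Yu_+\le\operatorname{div}(1_{\{u>0\}}F)+1_{\{u>0\}}f$.

*Proof.* Mollification in $(t,x)$ commutes with $Y$ and $\operatorname{div}$, and makes $Yu_\varepsilon$ locally integrable. So the mollified inequality can be tested with $\beta'(u_\varepsilon)\varphi$, where $0\le\varphi\in C_c^\infty$. For smooth $\beta$, let $\varepsilon\to0$. The other cases follow by approximating $\beta$, because $\nabla u=0$ a.e. on each level set. For $u_+$, first discard the nonnegative term containing $\beta''$. ∎

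Let $w\ge0$ be a solution and put $g_k=(1-w/k)_+$ for $k>0$. By Lemma 1, $Yg_k\le\operatorname{div}F_k$ for a field $F_k$ with
$$F_k\cdot\nabla g_k\ge\Lambda^{-1}k^{p-2}|\nabla g_k|^p,\qquad |F_k|\le\Lambda k^{p-2}|\nabla g_k|^{p-1}.$$
Lemma 1 with $\beta(s)=s^2/2$ and Young's inequality give, for compactly supported Lipschitz $\zeta\ge0$,

$$c\,k^{p-2}\int|\nabla g_k|^p\zeta^p\le\int g_k^2\,Y(\zeta^p)+Ck^{p-2}\int g_k^p|\nabla\zeta|^p,\tag{4}$$

where $c,C$ depend only on $p,\Lambda$. If $\zeta=\zeta_0(x-tv,v)$, inserting time cutoffs gives, for a.e. $s<t$,

$$\int g_k^2\zeta^p\,dx\,dv\,\Big|_s^t\le Ck^{p-2}\int_s^t\!\!\int|\nabla\zeta|^p.\tag{5}$$

Suppose that $w$ is defined in $\mathcal B_r$. Nonincreasing time cutoffs contribute terms of favourable sign. Hence $\zeta$ in (4) need not vanish at $t=0$, and $Yg_k\le\operatorname{div}F_k$ remains true when $g_k$ and $F_k$ are extended by zero to $t>0$.

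Following [PP, GM], we use Kolmogorov's fundamental solution $\Gamma_0$ of $Y-\Delta_v$. Put $\Gamma_1=(\nabla_v+t\nabla_x)\Gamma_0$. The kernels $\Gamma_0\ge0$ and $\Gamma_1$ are smooth off the origin. They are homogeneous of degrees $-4d$ and $-4d-1$ under $(r^2t,r^3x,rv)$, so they lie in $L^s_{\rm loc}$ for $1\le s<\kappa_0:=\frac{4d+2}{4d+1}$.

Write $g=g_k$, $F=F_k$ and $Yg=\operatorname{div}F-\mu$ with a measure $\mu\ge0$. For $0\le\zeta\in C_c^\infty$,

$$\zeta g=\Gamma_0*(gY\zeta-F\cdot\nabla\zeta-\zeta\mu)+\Gamma_1*\big(\zeta F-\nabla(\zeta g)\big),\tag{6}$$

where $\Gamma*f(z)=\int\Gamma(z'^{-1}\circ z)f(z')\,dz'$.

**Lemma 2.** There is $\nu=\nu(d,p,\Lambda)>0$ with the following property. If $w\ge0$ is a solution in a cylinder $Q$ of level $k$ and $|\{w<k\}\cap Q|\le\nu|Q|$, then $w\ge k/2$ in $\frac12Q$.

*Proof.* By (3), assume $Q=\mathcal B_1$ and $k=1$. Let $r_j=\frac12+2^{-j-1}$, $m_j=|\{w<r_j\}\cap\mathcal B_{r_j}|$ and $g=g_{r_j}$. Take a cutoff $\zeta$ equal to $1$ on $\mathcal B_{r_{j+1}}$ and supported, for $t<0$, in $\mathcal B_{(r_j+r_{j+1})/2}$. By (4),
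$$\int_{\operatorname{supp}\zeta}\big(g^p+|\nabla g|^p+|F|^{p'}\big)\le C^{j+1}m_j.$$
By Young's convolution inequality, both kernels map $L^q$ to $L^{\kappa_0q}$ on bounded sets, for $q=p$ and $q=p'$. Dropping $\mu$ in (6), we get $\zeta g\le f_1+f_2$ on $\mathcal B_1$, with
$$\int f_1^{\kappa_0p}+\int f_2^{\kappa_0p'}\le C^{j+1}m_j^{\kappa_0}.$$
Since $g\ge2^{-j-2}$ where $w<r_{j+1}$, Chebyshev's inequality gives $m_{j+1}\le C^{j+1}m_j^{\kappa_0}$. Hence $m_j\to0$ if $m_0$ is small. ∎

**Lemma 3 (two-phase limits).** Let $w_n\ge0$ solve equations (1) in $\mathcal B_{r_n}$, with $\Lambda$ fixed and $r_n\to\infty$. Along a subsequence, $w_n\to w\in[0,\infty]$ a.e. in $\{t<0\}$, and $g_k=(1-w/k)_+$ satisfies (4) and (5). With $\chi=1_{\{w<\infty\}}$, the following hold.

(a) If $p>2$, then $\chi$ is independent of $v$.

(b) If $p<2$, then $\chi(t,y+tv,v)$ is nonincreasing in $t$.

(c) If $Q\subset\{t<0\}$ has level $k$ and $|\{w\le k\}\cap Q|<\nu|Q|$, then $w_n\ge k/2$ in $\frac12Q$ for large $n$.

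*Proof.* Fix $k$ and apply (6) to $g=(1-w_n/k)_+$. By (4) and the identity $\int\zeta\,d\mu=\int(gY\zeta-F\cdot\nabla\zeta)$, the data in (6) are bounded as measures. Cutting off the kernels near the origin makes a uniformly small error in $L^1$, and the remaining smooth kernels give precompact families. So these truncations are precompact in $L^1_{\rm loc}$.

A diagonal argument over $k\in\mathbb N$ gives $w$, and (4) passes to the limit by lower semicontinuity. Note that $g_k\uparrow\chi$ as $k\to\infty$.

If $p>2$, then (4) bounds $\nabla g_k$ in $L^p_{\rm loc}$ uniformly for $k\ge1$. So $\nabla\chi\in L^p_{\rm loc}$, and (a) follows because $\chi$ is two-valued. If $p<2$, letting $k\to\infty$ in (5) gives (b). Part (c) follows from Lemma 2. ∎

## 3. Reduction to one oscillation estimate

In the setting of each of Theorems A and B we prove the following.

**(O)** *There is $N=N(d,p,\Lambda)\ge2$ such that every solution $0\le u\le1$ in $\mathcal B_N$ satisfies $\operatorname{osc}_{\mathcal B_{1/N}}u\le1-1/N$. For Theorem A we assume here that $|a(t,x,v)-a(t,x,0)|\le1/N$ in $\mathcal B_N$.*

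This suffices, by intrinsic scaling as in [D]. Put $\theta=1-1/N$. Choose $R$ so small that $R$ and $T=\theta^{2-p}R^p$ are at most $N^{-2}$. The map $S(z)=(Tt,TRx,Rv)$ sends $\mathcal B_N$ into $\mathcal B_{1/N}$. By (3), the function $\theta^{-1}(u\circ S-\inf_{\mathcal B_N}u\circ S)$ again satisfies the hypotheses of (O).

By induction, $\operatorname{osc}u\le\theta^j$ on $S^j\mathcal B_N\supset\mathcal B_{(TR)^j}$. Hence $\operatorname{osc}_{\mathcal B_r}u\le Cr^\alpha$ with $\alpha=\log\theta/\log(TR)$.

An arbitrary solution is brought to this form around any point $z_0$ by adding a constant and using (3) with $k=1+2\|u\|_\infty$ and a small $R$. This is uniform on compact sets. There, each small Euclidean ball of radius $r$ lies in some $z_0\circ\mathcal B_{Cr}$. So $u$ has a locally $C^\alpha$ representative, with the stated bound.

## 4. Proof of Theorem A

Suppose (O) fails for every $N$, with counterexamples $u_N$. Both $u_N$ and $1-u_N$ then have infimum less than $1/N$ on $\mathcal B_{1/N}$. For each $n$, take $N$ large and put
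$$w_n=n\,u_N(n^{p-2}t,\,n^{p-2}x,\,v),\qquad w_n'=n-w_n.$$
These are nonnegative solutions of equations (2) in $\mathcal B_n$, with infimum less than $1/n$ on $\mathcal B_{1/n}$. Their coefficients satisfy $a_n(t,x,v)-a_n(t,x,0)\to0$ uniformly.

Pass to limits $w,w'$ by Lemma 3. Then $w+w'=\infty$. We show that, after possibly exchanging the two sequences,

$$w\ge c\ \text{ in }\mathcal B_c\quad\text{for some }c>0.\tag{7}$$

Lemma 3(c), applied to a small cylinder of level $c/2$ at the origin, then gives a contradiction.

**Lemma 4.** Let $D$ be bounded and open, $K\subset D$ compact, and $t_1\le0$. Let $\phi\in C^2(D)$, with $\nabla\phi\ne0$ if $p<2$. Suppose that

* $Y\phi\le\operatorname{div}A_a(\nabla\phi)$ on $K$ for every constant $a\in\mathcal M$;
* $\phi\le w_n$ in $(D\setminus K)\cap\{t<t_1\}$ for large $n$.

Then $\phi\le w$ in $D\cap\{t<t_1\}$. The same holds for any fixed rescaling (3) of the sequence with $t_0=0$.

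*Proof.* Put $a_n^0=a_n(t,x,0)$ and $h_n=(\phi-w_n)_+$, which vanishes outside $K$ for $t<t_1$. Since $a_n^0$ is independent of $v$, the distribution $f=Y\phi-\operatorname{div}A_{a_n^0}(\nabla\phi)$ is a locally bounded function, and $h_nf\le0$. Apply Lemma 1 to $\phi-w_n$ with $\beta(s)=s_+^2/2$. By monotonicity of $A_{a_n}$,
$$\operatorname*{ess\,sup}_{t<t_1}\ \frac12\int h_n^2\,dx\,dv\le\int_{K\cap\{t<t_1\}}|A_{a_n^0}(\nabla\phi)-A_{a_n}(\nabla\phi)|\,|\nabla h_n|.$$
The right side tends to zero, because (4) with $k>\max_K\phi$ bounds $\nabla h_n$ in $L^p$. ∎

We use Hopf's radial barriers. The symmetric matrix $DA_a(\xi)$ has eigenvalues comparable to $|\xi|^{p-2}$. Hence there is $\mu_0(d,p,\Lambda)$ such that a radial function $G=G(r)$ on $\mathbb R^d$ satisfies

$$\operatorname{div}A_a(\nabla G)\ge c\,|G'|^{p-1}/r\quad\text{wherever } G'<0\text{ and }rG''\ge\mu_0|G'|,\tag{8}$$

for all $a\in\mathcal M$. Write $\langle v\rangle=(1+|v|^2)^{1/2}$.

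### 4.1. The case $p>2$

By Lemma 3(a), we may assume $\{w=\infty\}=E\times\mathbb R^d$ with $|E|>0$. Choose a Lebesgue point $t_0<0$ of the map $t\mapsto1_E(t,\cdot)\in L^1_{\rm loc}$ whose slice $E_{t_0}$ has positive measure. Choose a ball with $|B_{2\rho}(x_0)\setminus E_{t_0}|<\nu|B_{2\rho}|$.

For large $R$, Lemma 3(c) applies to $Q_{2\rho/R,R}(t_0,x_0,0)$, whose level tends to infinity with $R$. Thus for every $V$ there is $\sigma>0$ such that

$$w_n\ge V\ \text{ in }(t_0-\sigma,t_0)\times B_\rho(x_0)\times B_V\quad\text{for large }n.\tag{9}$$

Let $G(\eta)=e^{-\mu|\eta|^2}-e^{-\mu}$, with $\mu$ so large that (8) applies for $|\eta|\ge\frac12$. There are $c_0,q>0$ such that
$$\operatorname{div}A_a(\nabla G)\ge c_0\big(|\eta\cdot\nabla G|-qG\big)\qquad(|\eta|\le1,\ a\in\mathcal M).$$
Indeed, (8) gives this on $\frac12\le|\eta|\le1$ for small $c_0$. On $|\eta|\le\frac12$ the left side is bounded, because $p>2$, and we take $q$ large.

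Put $s=t-t_0$ and $y=x-x_0-sv$, so that $Yy=0$. With $m=p+q(p-2)$, define
$$\Phi=H\ell^{-q}G(y/\ell),\qquad \ell(s)^m=(\rho/2)^m+\frac{c_0m}{p+1}H^{p-2}s_+^{p+1}.$$
Choose the constant $H$ so large that $\ell(|t_0|)>|x_0|$. Then $\Phi(0)>0$. For $s\ge0$ we have $\ell'/\ell=c_0(H\ell^{-q})^{p-2}(s/\ell)^p$. Therefore, where $s\ge0$ and $\eta=y/\ell$ satisfies $|\eta|\le1$,
$$Y\Phi=c_0(H\ell^{-q})^{p-1}(s/\ell)^p\big(|\eta\cdot\nabla G|-qG\big)\le\operatorname{div}A_a(\nabla\Phi).$$

Set $\phi=\Phi-\delta(1+s)-\varepsilon\langle v\rangle$, where $0<\delta(1+|t_0|)<\Phi(0)/2$. The set $K=\{\phi\ge0,\ 0\le s\le|t_0|\}$ is compact and lies in $\{|y|<\ell\}$. On $K$, the first two $v$-derivatives of $\Phi$ are bounded independently of $\varepsilon$. Since $DA_a$ is continuous, for small $\varepsilon\in(0,1)$ we have $Y\phi\le\operatorname{div}A_a(\nabla\phi)$ on $K$, and also $\phi(0)>0$.

Take $V=\varepsilon^{-1}\sup\Phi$ in (9), and shrink $\sigma$ so that $\sigma<1$ and $\sigma V<\rho/2$. If $-\sigma<s<0$ and $\phi>0$, then $|v|<V$ and $|y|<\rho/2$. Hence $|x-x_0|<\rho$, and $\phi\le V\le w_n$ there. Lemma 4 now applies with $t_1=0$ and $D$ the intersection of $\{s>-\sigma\}$ with a large ball. This proves (7).

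### 4.2. The case $p<2$

Put $y=x-tv$. Let $S$ be the set of $(y,v)$ such that $w(t,y+tv,v)=\infty$ for a.e. $t<0$. Define $S'$ in the same way from $w'$.

For almost every $(y,v)\notin S$, Lemma 3(b) shows that $w$ is finite on this characteristic at all sufficiently early times. At those times $w'=\infty$, so $(y,v)\in S'$, again by Lemma 3(b). We may therefore assume $|S|>0$.

Choose a Lebesgue point $v_0$ of $v\mapsto1_S(\cdot,v)\in L^1_{\rm loc}$ such that $S_0=\{y:(y,v_0)\in S\}$ has positive measure. Let $y_0$ be a density point of $S_0$. Fix $\rho\in(0,1)$ with
$$\rho^{-p/(2-p)}\ge2,\qquad |B_{5\rho}(y_0)\setminus S_0|<\tfrac\nu2|B_\rho|.$$

**Step 1: a slab of positivity.** Rescale $w_n$ and $w$ by (3) with $z_0=(0,0,v_0)$ and $R=1/T$, and call the results $\tilde w_n$ and $\tilde w$. This rescaling preserves $y$, so $\tilde w=\infty$ wherever $(y,v_0+v/T)\in S$. Moreover, $1_S(y,v_0+v/T)\to1_{S_0}(y)$ in $L^1_{\rm loc}$ as $T\to\infty$.

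Given $V$, let $\Sigma_V=\{-2\le t\le0,\ |y-y_0|\le\rho,\ |v|\le V\}$. For $z_1\in\Sigma_V$, the cylinder $Q_{1,\rho}(z_1)$ has level at least $2$. For fixed $(t,v)$, its section in $y$ is a ball of radius $\rho$ inside $B_{5\rho}(y_0)$. So for $T\ge T(V)$, Lemma 3(c) applies to all these cylinders. A finite covering gives

$$\tilde w_n\ge1\ \text{ in }\Sigma_V\quad\text{for large }n.\tag{10}$$

**Step 2: spreading to $x=0$.** Let $M=|y_0|+2$ and $G(\xi)=(\rho/2)^\mu(|\xi|^{-\mu}-M^{-\mu})$ with $\mu\ge\mu_0$. On $\rho/2\le|\xi|\le M+1$ we have $G\le1$ and, by (8), $\operatorname{div}A_a(\nabla G)\ge c_0>0$.

Take a smooth $\theta(t)\in[0,1]$ equal to $1$ for $t\le-\frac32$ and to $0$ for $t\ge-1$. Put $\Phi=\kappa(G(y-y_0)-\theta(t))$. Since $p<2$, we can fix $\kappa\in(0,1)$ so small that, when $y-y_0$ lies in this annulus,
$$Y\Phi=-\kappa\theta'\le\tfrac12c_0\kappa^{p-1}|t|^p,\qquad \operatorname{div}A_a(\nabla\Phi)\ge c_0\kappa^{p-1}|t|^p.$$

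Let $c_1=\frac\kappa2\min_{\rho\le|\xi|\le M-1}G>0$. Fix a cylinder $Q_*$ at the origin, of level $c_1/2$, inside $\{-1<t<0,\ |y|<1,\ |v|<1\}$. Choose $\delta\in(0,1)$ with $|Q_*\cap\{t\ge-\delta\}|<\nu|Q_*|$. Put $\phi=\Phi-\varepsilon\langle v\rangle$ and
$$D=\{-2<t<-\delta/2,\ \ \rho/2<|y-y_0|<M+1,\ \ |v|<2/\varepsilon\},$$
$$K=\{-3/2\le t\le-\delta,\ \ \rho\le|y-y_0|\le M,\ \ |v|\le1/\varepsilon\}.$$

On $D$, the first two $v$-derivatives of $\Phi$ are bounded, and both $|\nabla\Phi|$ and $\operatorname{div}A_a(\nabla\Phi)-Y\Phi$ have positive lower bounds. All these bounds are independent of $\varepsilon$. So for small $\varepsilon<c_1/2$ we have $\nabla\phi\neq0$ and $Y\phi\le\operatorname{div}A_a(\nabla\phi)$ in $D$.

Now fix $V=2/\varepsilon$ and $T=T(V)$. At a point of $D\setminus K$ with $t<-\delta$, either $\phi\le0$, or $|y-y_0|<\rho$ and $\phi\le1\le\tilde w_n$. Lemma 4 and (10) give $\tilde w\ge c_1$ in $Q_*\cap\{t<-\delta\}$. By Lemma 3(c), $\tilde w_n\ge c_1/4$ in $\frac12Q_*$. Scaling back, we find $c_2\in(0,1)$ with
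$$w_n\ge c_2\ \text{ in }(-c_2,0)\times B_{c_2}\times B_{c_2}(v_0)\quad\text{for large }n.$$

**Step 3: spreading to $v=0$.** Define $G$ as in Step 2, now with $\rho=c_2$ and $M=|v_0|+2$. Put
$$\phi=\kappa\big(G(v-v_0)-4c_2^{-2}|(t,x)|^2\big),$$
$$D=\{|(t,x)|<c_2,\ c_2/2<|v-v_0|<M+1\},\qquad K=\{|(t,x)|\le c_2/2,\ c_2\le|v-v_0|\le M\}.$$
For small $\kappa\le c_2$ we have $Y\phi\le C\kappa\le c_0\kappa^{p-1}\le\operatorname{div}A_a(\nabla\phi)$. In $(D\setminus K)\cap\{t<0\}$, either $\phi\le0$ or $\phi\le c_2\le w_n$. Lemma 4 gives $w\ge\phi$ in $D\cap\{t<0\}$. Together with Step 2, this proves (7) and Theorem A. ∎

## 5. Proof of Theorem B

Here $d=1$ and $p>2$. A function with $\partial_vw\in L^p_{\rm loc}$ has a trace $w^0(t,x)=w(t,x,0)$. Fix a smooth cutoff $0\le\omega\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

**Proposition 5.** There is an integer $n=n(p,\Lambda)\ge3$ with the following property. Let $w\ge0$ be a solution in $\mathcal B_n$ such that
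$$m_1(w):=\big|\{w^0\ge n\}\cap((-3,-2)\times(-1,1))\big|\ge\tfrac12,$$
$$m_2(w):=\big|\{\tfrac1n<w^0<n\}\cap((-n,0)\times(-n,n))\big|\le\tfrac1n.$$
Then $w\ge1$ in $\mathcal B_1$.

*Proof.* Suppose there is a counterexample $w_n$ for every $n$. Let $w$, $g_k$ and $\chi=1_Z(t,x)$ be given by Lemma 3.

**Step 1: the trace has two phases.** For a function $h$ of one variable,
$$|h(0)|\le r^{-1}\|h\|_{L^1(0,r)}+r^{1/p'}\|h'\|_{L^p(0,r)}.$$
So convergence in $L^1_{\rm loc}$, with $v$-derivatives bounded in $L^p_{\rm loc}$, implies convergence of traces in $L^1_{\rm loc}$. Thus $(1-w_n^0/k)_+\to g_k^0$ as $n\to\infty$, and $g_k^0\to1_Z$ as $k\to\infty$.

By the bound on $m_2$, we have $(1-w_n^0/k)_+-1_{\{w_n^0<n\}}\to0$ in $L^1_{\rm loc}$. So $g_k^0$ is independent of $k$. Using also the bound on $m_1$, we obtain

$$g_k^0=1_Z,\qquad g_k\le1_Z,\qquad \big|((-3,-2)\times(-1,1))\setminus Z\big|\ge\tfrac12.\tag{11}$$

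**Step 2: no flux through $v=0$.** We claim that (4) holds for $g_k$ with all integrals restricted to $\{v>0\}$, even if $\zeta$ does not vanish at $v=0$.

Fix $k$ and $\zeta$. Constants $C'$ may depend on them. Let $g=(1-w_n/k)_+$, with flux $F$. For $0<\varepsilon<1$, define $\beta$ on $[0,1]$ by $\beta(0)=0$ and $\beta'(s)=\min\{s,(1-s)/\varepsilon\}$. Lemma 1 gives
$$Y\beta(g)+F\partial_vg\le\partial_v(\beta'(g)F)+C'\varepsilon^{-1}|\partial_vw_n|^p1_{\{w_n<k\varepsilon\}}.$$
By (4) at level $k\varepsilon$, the integral of $|\partial_vw_n|^p1_{\{w_n<k\varepsilon\}}$ over $\operatorname{supp}\zeta$ is at most $C'\varepsilon^2$.

Test with $\zeta^p\lambda_r$, where $\lambda_r=\min\{1,v_+/r\}$. Since $\beta'(g)\le g$ and $F$ is bounded in $L^{p'}_{\rm loc}$, the inequalities of Young and Hölder give
$$ck^{p-2}\!\int|\partial_vg|^p\zeta^p\lambda_r\le\int2\beta(g)Y(\zeta^p)\lambda_r+Ck^{p-2}\!\int g^p|\partial_v\zeta|^p\lambda_r+C'\varepsilon+\frac{C'}r\|\beta'(g)\|_{L^p(U_r)}.$$
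Here $U_r$ is the product of the $(t,x)$-projection of $\operatorname{supp}\zeta$ with $(0,r)$.

Let $n\to\infty$, which replaces $g$ by $g_k$. Since $\beta'(0)=\beta'(1)=0$, (11) shows that $\beta'(g_k)$ has zero trace. By Poincaré's inequality, the last term is at most $C'\varepsilon^{-1}\|\partial_vg_k\|_{L^p(U_r)}$, which tends to zero as $r\to0$. Finally let $\varepsilon\to0$, so that $2\beta(s)\to s^2$. This proves the claim.

**Step 3: no jump in $x$.** Let $M\ge1$ and $k^{p-2}=L^{p+1}$. Apply Step 2 with $\zeta=\psi(t,x)\,\omega(v/(ML))$, and put $\Psi=\psi^p$.

Any $h$ with $h(0)=1$ satisfies $\int_0^1(|h'|^p+vh^2)\,dv\ge c$. Taking $h(v)=g_k(t,x,Lv)$, we get for a.e. $(t,x)\in Z$
$$\int_0^L\big(k^{p-2}|\partial_vg_k|^p+vg_k^2\big)\,dv\ge cL^2.$$
Move the term containing the negative part $(\partial_x\Psi)_-$ to the left side of (4), and use $g_k\le1_Z$. This yields
$$cL^2\int_Z\min\{\Psi,(\partial_x\Psi)_-\}\le CM^2L^2\int_Z(\partial_x\Psi)_++CML\int|\partial_t\Psi|+CL^2M^{1-p}\int\Psi.$$

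Divide by $L^2$ and let $L\to\infty$. The time derivative disappears, so we can localize in $t$. Thus, for a.e. $t$, the slice $Z_t$ satisfies

$$c\int_{Z_t}\min\{\Psi,(\Psi')_-\}\,dx\le CM^2\int_{Z_t}(\Psi')_+\,dx+CM^{1-p}\int\Psi\,dx\tag{12}$$

for all $M\in\mathbb N$ and all $\Psi=\psi(x)^p$ of the following kind: $\psi$ is the tent function of height $1$ with support $[x_-,x_+]$ and peak at $x_*$, where $x_-<x_*<x_+$ are rational.

Suppose that $\mathbb R\setminus Z_t$ has a density point $x_0$. Let $x_-\uparrow x_0$ and $x_*\downarrow x_0$. Then
$$\int_{Z_t}(\Psi')_+\le p\,\frac{|Z_t\cap(x_-,x_*)|}{x_*-x_-}\to0.$$
Next let $M\to\infty$ in (12). We find $|Z_t\cap(x_0,x_+)|=0$ for every rational $x_+>x_0$. The reflection $(x,v)\mapsto(-x,-v)$ gives the same to the left of $x_0$. So $|Z_t|=0$.

**Step 4: conclusion.** By (11) and Step 3, $g_k(s,\cdot,\cdot)=0$ for a set of times $s\in(-3,-2)$ of positive measure. Use (5) with $\zeta=\omega((x-tv)/L)\,\omega(v/L)$ and $k$ fixed. Its right side is at most $Ck^{p-2}L^{2-p}$, which tends to zero as $L\to\infty$. Hence $w=\infty$ for $-2<t<0$.

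The cylinder $Q=Q_{2,2}(0)$ has level greater than $2$, and $\frac12Q\supset\mathcal B_1$. Lemma 3(c) gives $w_n\ge1$ in $\mathcal B_1$ for large $n$, a contradiction. ∎

*Proof of (O).* Take $n$ from Proposition 5, and put
$$J=33n^3,\qquad k_j=n^{-2j},\qquad T_j=k_j^{(2-p)/(p+1)}\quad(1\le j\le J),\qquad T_*=24nT_J.$$
Let $0\le u\le1$ be a solution in $\mathcal B_{3T_*}$. Replacing $u$ by $1-u$ if necessary, assume that $u^0\ge\frac12$ on at least half of $(-2T_*,-T_*)\times(-1,1)$. For $\tau\in(-2T_*,-T_*)$, the function
$$w_{j,\tau}=k_j^{-1}u(\tau+T_jt,\,x,\,v/T_j)$$
is a solution in $\mathcal B_n$, by (3).

Since $nk_j\le\frac12$, Fubini's theorem shows that the mean of $m_1(w_{j,\tau})$ over $\tau$ is at least $(T_*-6T_J)/T_*\ge\frac34$. Also $m_1\le2$. So for each $j$, we have $m_1\ge\frac12$ for a proportion at least $\frac18$ of the $\tau$.

The intervals $(k_j/n,nk_j)$ are disjoint. Hence the means of $m_2(w_{j,\tau})$, summed over $j$, are at most
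$$\frac n{T_*}\big|(-3T_*,-T_*)\times(-n,n)\big|=4n^2.$$
So for some $j$, the proportion of $\tau$ with $m_2>1/n$ is at most $4n^3/J<\frac18$.

Proposition 5 therefore applies to some $w_{j,\tau}$. It gives
$$u\ge k_J\quad\text{in }(\tau-1,\tau)\times(-1,1)\times(-1/T_J,1/T_J).$$

Let $r=1/(10T_*)$ and $k\le k_J$. Apply (5) to $u$ with $\zeta=\omega((x-tv)/r)\,\omega(v/r)$, starting at a time $s\in(\tau-1,\tau)$. The initial term vanishes, so
$$\int(1-u/k)_+^2\zeta^p\,dx\,dv\le Ck^{p-2}\quad\text{for a.e. }t\in(-1,0),$$
with $C=C(p,\Lambda)$.

Put $R^p=(k/2)^{p-2}$ and $Q=Q_{1,R}(0)$, which has level $k/2$ and measure $4R^2$. For small $k$ we have $\zeta=1$ on $Q$, and so $|\{u<k/2\}\cap Q|\le CR^p$. Because $p>2$, this is at most $\nu|Q|$ for a small $k=k(p,\Lambda)$. Lemma 2 gives $u\ge k/4$ in $\frac12Q$. This proves (O) and Theorem B. ∎

## 6. Proof of Theorem C

We trap a solution between two explicit barriers. It suffices to take $d=2$ in case (i) and $d=1$ in case (ii). In higher dimensions, extend $a$ by an identity block and let $u$ be independent of the extra variables.

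**Lemma 6.** Let $I=[t_0,t_1)$, let $U\subset\mathbb R^{2d}$ be a ball, and let $a(z)\in\mathcal M$ be measurable. For $i=1,2$, let $0\le h_i\le1$ and $K_i\ge0$ vanish outside $I\times U$, with $h_i\in C(I;L^1)$. Assume that $\nabla h_i\in L^p$ and $K_i\in L^\infty$ on compact subintervals of $I$, and that
$$Yh_i\le\operatorname{div}A_a(\nabla h_i)+K_i(1-h_i)\ \text{ in }(t_0,t_1)\times\mathbb R^{2d},\qquad h_1h_2=K_1h_2=K_2h_1=0.$$
If $h_1(t_0)\le u_0\le1-h_2(t_0)$, then there is a weak solution of
$$Yu=\operatorname{div}A_a(\nabla u)+K_1(1-u)-K_2u\quad\text{in }(t_0,t_1)\times U$$
with $u(t_0)=u_0$ and $h_1\le u\le1-h_2$.

*Proof.* Embed $U$ in a large torus. Replace $v$ in $Y$ by a smooth periodic function of $v$ that equals $v$ near $\overline U$. Then $Y$ is still skew-symmetric, and Lemma 1 still holds. Put $K=K_1+K_2$.

We use the Galerkin–Minty method [L]. The Fourier–Galerkin approximations $u_m$ satisfy
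$$\tfrac12\|u_m(t)\|_2^2+\int_{t_0}^t\!\!\int\big(A_a(\nabla u_m)\cdot\nabla u_m+Ku_m^2-K_1u_m\big)=\tfrac12\|u_m(t_0)\|_2^2.$$
Their Fourier coefficients are equicontinuous on compact subintervals of $I$. So along a subsequence, $u_m(t)\rightharpoonup u(t)$ in $L^2$ for each $t$. Also $\nabla u_m\rightharpoonup\nabla u$ in $L^p$ and $A_a(\nabla u_m)\rightharpoonup F$ in $L^{p'}$ on these subintervals. Thus $Yu=\operatorname{div}F+K_1-Ku$.

Weak continuity and the bound $\|u(t)\|_2^2\le\|u_0\|_2^2+C(t-t_0)$ give $u(t)\to u_0$ in $L^2$ as $t\downarrow t_0$. Mollify the equation in $(t,x)$ and test with the mollified $u$. This shows that $u$ satisfies the same energy identity for a.e. $t$, with $F$ as flux. By lower semicontinuity,
$$\limsup_m\int_{t_0}^t\!\!\int A_a(\nabla u_m)\cdot\nabla u_m\le\int_{t_0}^t\!\!\int F\cdot\nabla u.$$
Monotonicity then gives $\int_{t_0}^t\!\int(F-A_a(\Xi))\cdot(\nabla u-\Xi)\ge0$ for all $\Xi\in L^p$. Hence $F=A_a(\nabla u)$.

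Finally, $h_1$ is a subsolution and $1-h_2$ a supersolution of the equation for $u$. By monotonicity and Lemma 1, the integrals of $(h_1-u)_+$ and $(u-1+h_2)_+$ over the torus are nonincreasing in time. Both vanish initially. ∎

In both examples below, $a$ is invariant under $(x,v)\mapsto(-x,-v)$. We define $h_2,K_2$ as the reflections of $h_1,K_1$ under this map, and take $u_0=h_1(t_0)$.

### 6.1. The case $p>2$, $d=2$

On $\mathbb R^2\setminus\{0\}$ use the off-centre polar coordinates
$$v=r\big(\cos\vartheta-\tfrac12,\ \sin\vartheta\big),\qquad\text{with Jacobian } J=r\big(1-\tfrac12\cos\vartheta\big).$$
Let $\gamma=\frac{p+1}{p-2}$ and $G(v)=r^\gamma$. The sublevel sets of $G$ are discs whose mean velocity points in the direction $-e_1$. Define
$$F=\frac1{(p-2)J}\left[\frac{3r^{\gamma+3}}{4(\gamma+3)}\,\partial_rv+r^{\gamma+2}\Big(\frac{\sin2\vartheta}8-\frac{5\sin\vartheta}4\Big)\partial_\vartheta v\right].$$
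Then $F\cdot\nabla G>0$ for $v\ne0$, and
$$(p-2)J\operatorname{div}F=r^{\gamma+2}\Big(\frac34+\frac{\cos2\vartheta}4-\frac{5\cos\vartheta}4\Big)=-Jv_1G.$$
The field $F$ is homogeneous of degree $\gamma+2=(\gamma-1)(p-1)$. Both $F$ and $G$ are $C^1$ across the origin.

With $e=\nabla G$, put

$$a_0=(F\cdot e)^{\frac2p-2}F\otimes F+I-\frac{e\otimes e}{|e|^2}.\tag{13}$$

This matrix is symmetric and positive definite, and $A_{a_0}(e)=F$. It is smooth for $v\ne0$ and homogeneous of degree zero, hence uniformly elliptic.

Set $a(z)=a_0(\operatorname{sgn}(x_1)v)$. By the formula for $\operatorname{div}F$, the function
$$w=x_1^{-1/(p-2)}G(v)$$
satisfies (2) in $\{x_1>0\}$. For $0\le t<\frac14$, define $K_1=0$ and
$$h_1=\big(1-w-(|x|+2t-1)_+\big)_+\ \text{ for }x_1>0,\qquad h_1=0\ \text{ for }x_1\le0.$$

Where $h_1>0$ we have $|x|<2$ and $r^{p+1}<x_1$, so $|v|\le\frac32r<2$. Hence $Y(|x|+2t-1)_+\ge0$ there. By Lemma 1, $h_1$ is a subsolution in $\{x_1>0\}$.

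Moreover $|\nabla h_1|\le Cx_1^{-1/(p+1)}$, so $\nabla h_1\in L^p$. Cutting off a test function in the layer $0<x_1<\varepsilon$ produces a transport error $O(\varepsilon^{3/(p+1)})$. So $h_1$ is also a subsolution across $x_1=0$.

Lemma 6 gives a solution $0\le u\le1$ of (2) such that, for $0<t<\frac14$ and $|x|<\frac12$,
$$u\ge1-Cx_1^{-1/(p-2)}|v|^\gamma\quad(x_1>0),\qquad u\le C|x_1|^{-1/(p-2)}|v|^\gamma\quad(x_1<0).$$
Its essential oscillation is $1$ in every neighbourhood of each point $(t,0,0)$ with $0<t<\frac14$. This proves (i).

### 6.2. The case $1<p<2$, $d=1$

Put $b=\frac1{2-p}>1$, so that $b(p-1)=b-1$. Let $\eta=x/t$ and $\sigma=v/\eta$. In the region
$$\mathcal C=\{t<0,\ x<0,\ \tfrac12<\sigma<\tfrac{15}2\}$$
we have $Y\eta=(1-\sigma)\eta/|t|$ and $Y\sigma=\sigma(\sigma-1)/|t|$. Therefore $w=|t|^b\eta^{-pb}W(\sigma)$ satisfies

$$Yw=\partial_v\big(\alpha(tv/x)\,|\partial_vw|^{p-2}\partial_vw\big)\tag{14}$$

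in $\mathcal C$, provided that
$$\big(\alpha|W'|^{p-2}W'\big)'=\mathcal H[W]:=b(p\sigma-p-1)W+\sigma(\sigma-1)W'.$$

Let $s=(2\sigma-8)/7\in(-1,1)$. Take $W=1+\varepsilon P$, where $P=|s|^{p'}(1-s^2)^{1-b}$. Write $f\asymp g$ if $f/g$ lies between two positive constants. Then
$$P'\asymp\operatorname{sgn}(s)|s|^{p'-1}(1-s^2)^{-b},\qquad |P'|^{p-2}P'\asymp s(1-s^2)^{1-b}.$$
Near both endpoints, $\sigma(\sigma-1)P'$ is positive and dominates $P$. At $\sigma=\frac12$ this is because both $\sigma(\sigma-1)$ and $P'$ are negative. Thus
$$c(1-s^2)^{-b}-C\le\mathcal H[P]\le C(1-s^2)^{-b}.$$
On the other hand,
$$\int_4^\sigma\mathcal H[1]=b(\sigma-4)\big(\tfrac p2\sigma+p-1\big)\asymp s.$$
For a small fixed $\varepsilon>0$, it follows that $\int_4^\sigma\mathcal H[W]\asymp s(1-s^2)^{1-b}$. Consequently
$$\alpha(\sigma):=\frac{\int_4^\sigma\mathcal H[W]}{|W'|^{p-2}W'}\asymp1.$$
Put $\alpha=1$ wherever it has not been defined. Then (14) is equation (2) with $a=\alpha^{2/p}$, and $w$ satisfies it in $\mathcal C$.

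For $-1\le t<0$, define $h_1=(1-w-(\eta-2)_+)_+$ in $\mathcal C$ and $h_1=0$ elsewhere. Where $h_1>0$ we have $\eta<3$, so $|x|<3$ and $0<v<23$. Also $w\to\infty$ as $\eta\to0$ or $s\to\pm1$. So on compact subintervals of $[-1,0)$, the function $h_1$ is Lipschitz and compactly supported in $\mathcal C$.

On $\{h_1>0\}$ we have $-Y\eta\le20/|t|$ and $1-h_1\ge w\ge3^{-pb}|t|^b$. By Lemma 1, the hypotheses of Lemma 6 hold with
$$K_1=20\cdot3^{pb}\,|t|^{-1-b}\,1_{\{h_1>0,\ \eta>2\}}.$$
Both $K_i$ vanish for $|v|\le1$. We obtain a solution $u$ of (14) in $\mathcal B_1$ with $h_1\le u\le1-h_2$.

We now continue $u$ past $t=0$. By (4), $\partial_vu\in L^p$ up to $t=0$, locally in $(x,v)\in(-1,1)^2$. The equation then shows that $u(t)$ has a weak-$*$ limit on this square as $t\uparrow0$, with values in $[0,1]$. Extend this limit by zero and use it as initial datum in Lemma 6 on $[0,1)$, with $h_i=K_i=0$. Adding the two weak formulations gives a solution of (14) in $(-1,1)^3$.

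For each fixed $\eta\in(0,\frac14)$,
$$h_1(t,\eta t,4\eta)=h_2(t,-\eta t,-4\eta)=\big(1-|t|^b\eta^{-pb}\big)_+\longrightarrow1\quad\text{as }t\uparrow0.$$
The $h_i$ are continuous for $t<0$, and $\eta$ can be arbitrarily small. Hence $u$ has essential supremum $1$ and essential infimum $0$ in every neighbourhood of the origin. This proves (ii). ∎
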